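# Magnetic flows that are Zoll at arbitrarily small energies come from complex space forms

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $Q$ be a closed connected manifold of dimension $2m$, with a smooth Riemannian metric $g$ and a symplectic form $\beta$. The magnetic flow on $TQ$ is defined by $g(\nabla^{LC}_t\dot\gamma,\cdot)=\beta(\dot\gamma,\cdot)$. It preserves the energy $E=\frac12g(\dot\gamma,\dot\gamma)$. An energy level is *Zoll* if the flow on it is a smooth reparametrization of a free circle action.

**Known results.** On complex space forms all small energy levels are Zoll, with period $2\pi/\sqrt{1+2\kappa E}$, where $\kappa$ is the holomorphic sectional curvature [A, B]. A single Zoll level does not force constant curvature, even on surfaces [BP]. On surfaces, a sequence of Zoll levels tending to zero does force it [AB].

In higher dimensions the best result I know is due to Benedetti, Bimmermann and Sanjay [BBS]. If such a sequence exists then, after multiplying $\beta$ by a positive constant, $\beta=g(J\cdot,\cdot)$ for an almost Kähler structure $J$. Moreover, a combination of the Chern holomorphic sectional curvature and the Nijenhuis tensor is constant. They conclude that $Q$ is a complex space form *provided $J$ is integrable*, and leave the non-integrable case open. Related integrability theorems under curvature hypotheses, such as [LU] in dimension four, need extra assumptions when the curvature is negative.

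We remove the integrability assumption in every dimension and for every sign of the curvature.

**Theorem.** *The following are equivalent.*

1. *The magnetic flow is Zoll along a sequence of energies tending to $0$.*
2. *It is Zoll at every sufficiently small positive energy.*
3. *The metric $g$ is Kähler of constant holomorphic sectional curvature, and $\beta$ is a positive constant multiple of its Kähler form.*

Only (1)⇒(3) needs proof, so assume (1). We use two facts from [BBS, first main theorem and Corollary 4.4]. After rescaling $\beta$, the structure is almost Kähler, and the minimal periods on the Zoll levels tend uniformly to $2\pi$.

As suggested in [BBS], we compute the next obstruction to periodicity (§3). It contains an unknown constant $c$. We prove $c=0$ by reducing the flow modulo large primes (§§4–6), using the idea of $p$-curvature [K]. Positive curvature is then treated by Sekigawa's integral method [S] (§6). Nonpositive curvature is treated by a Bochner argument on the set of directions in which the torsion exerts no force (§7).

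## 2. Preliminaries

Identify $v\in V=T^{1,0}Q$ with the real vector $v+\bar v$, and put $\langle x,y\rangle=g(x,\bar y)$. Then $E=|v|^2$. Let $S=\{|v|=1\}$. Indices refer to unitary frames, and repeated indices are summed.

Let $\nabla$ be the Chern connection, $\Theta$ its torsion, and $R(A,B,C,D)=g(R(A,B)C,D)$. We have $\Theta(V,\bar V)=0$ and $\Theta(V,V)\subset\bar V$. The tensor $N(x,y,z)=g(\Theta(x,y),z)$ on $V$ is skew in $x,y$ and has zero cyclic sum. It vanishes exactly when $J$ is integrable. The Bianchi identities give
$$R_{i\bar jk\bar l}-R_{k\bar ji\bar l}=N_{iks}\bar N_{jsl},\qquad R_{ijk\bar l}=-\nabla_{\bar l}N_{ijk},\tag{2.1}$$
$$\nabla_{\bar j}\nabla_{\bar l}N_{pik}=\nabla_pR_{i\bar jk\bar l}-\nabla_iR_{p\bar jk\bar l}+N_{pis}R_{\bar s\bar jk\bar l}.\tag{2.2}$$

For $\psi\in V^*$ define $\psi^\sharp\in V$ by $\psi=\langle\cdot,\psi^\sharp\rangle$. The following objects depend on $v$:
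$$\nu=N(v,\cdot,v),\qquad u=\nu^\sharp,\qquad \phi=|\nu|^2,\qquad K=R(v,\bar v,v,\bar v),$$
$$\mathcal R(y)=\operatorname{Re}R(y,\bar v,v,\bar y),\qquad Gy=2N(v,\cdot,y)-N(v,y,\cdot).$$
Thus $u\perp v$, and $G:V\to V^*$ is the fibre derivative of $\nu$.

Let $D,\bar D$ be the horizontal lifts of $v,\bar v$, acting covariantly on pulled-back tensors. Put $Z=\sum(v_j\partial_{v_j}-\bar v_j\partial_{\bar v_j})$. The magnetic vector field is $iZ+X$, where $X$ is the geodesic spray.

**Lemma 1.** *The section $\nu$ has a zero on every fibre $S_q$. If $G=0$ at all these zeros, then $N_q=0$.*

*Proof.* If $\nu$ had no zero, the map $v\mapsto u/|u|$ would have degree $\pm2^m$, because $\nu$ is holomorphic and quadratic. But this map is homotopic to the identity, because $u\perp v$.

If $G=0$ at $v$, then $N(v,\cdot,\cdot)=0$, so $v$ annihilates $N$ in every slot. Under the hypothesis, the zeros of $\nu$ therefore form a subspace $V_0$, and $N$ descends to $V/V_0$. The same degree argument gives $V/V_0=0$. ∎

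Under $(v,\varepsilon)\mapsto\varepsilon v$, the magnetic field becomes $iZ+\varepsilon X$ on $S$. Through each $v$ take a small transversal to $iZ$, smoothly and equivariantly under rotations. Let $2\pi T(v,\varepsilon)$ be the return time near $2\pi$.

The return point equals $v$ on the Zoll levels, so it agrees with $v$ to infinite order at $\varepsilon=0$. Until §4 we close up the orbits and ignore errors $O(\varepsilon^\infty)$.

For a small loop, let $2\pi\mathcal A$ be the $\beta$-area of a small spanning disc. The action $I=2ET-\mathcal A$ of the orbits satisfies $dI=T\,dE$, by the first variation formula. Hence the Taylor coefficients of $I$ in $\varepsilon$ are constant on $S$. The odd ones vanish, by the symmetry $(v,\varepsilon)\mapsto(-v,-\varepsilon)$. We can therefore define constants $\kappa,c$ by
$$E=f(I)=I+\tfrac\kappa2I^2+cI^3+\cdots,\qquad T=1/f'(I).$$

## 3. Two pointwise identities

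**Proposition 2.** *On $S$ we have*
$$K+\tfrac13|\nu|^2=\kappa,\tag{3.1}$$
$$8\operatorname{Re}\langle D\bar D\nu,\nu\rangle+8\mathcal R(u)+|D\nu|^2+16|\bar D\nu|^2=36c.\tag{3.2}$$
*In particular $c\ge0$, by Lemma 1.*

Identity (3.1) corresponds to the curvature identity of [BBS], but our torsion term has the opposite sign. We derive it independently. The difference disappears once $N=0$.

Identities (2.1) and (3.1) determine the $(1,1)$ curvature by polarization:
$$R_{i\bar jk\bar l}=\tfrac\kappa2(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj})+\Phi_{i\bar jk\bar l},\tag{3.3}$$
$$\Phi_{i\bar jk\bar l}=N_{isk}\bar N_{jsl}-\tfrac13(N_{isk}+N_{ksi})(\bar N_{jsl}+\bar N_{lsj}).$$
For $y\perp v$, put $a=N(v,y,\cdot)$ and $b=N(v,\cdot,y)$, so that $N(y,\cdot,v)=b-a$. Then (3.3) gives
$$\begin{aligned}R(v,\bar v,y,\bar y)&=\tfrac\kappa2|y|^2-\tfrac13\big(|a|^2+|b|^2-4\operatorname{Re}\langle a,b\rangle\big),\\ \mathcal R(y)&=\tfrac\kappa2|y|^2-\tfrac13\big(|a|^2+|b|^2-\operatorname{Re}\langle a,b\rangle\big).\end{aligned}\tag{3.4}$$

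*Proof of Proposition 2.* **Step 1: a variational principle.** For a $2\pi$-periodic loop, let $\mathcal E$ be the mean of $E(\dot\gamma)$. The orbits, rescaled to period $2\pi$, are critical points of $\mathcal E-T\mathcal A$. Along this family,
$$\mathcal A=2f/f'-I=I-\kappa I^2+\cdots,\qquad d\mathcal E/d\mathcal A=T=1-\kappa\mathcal A-3c\mathcal A^2+\cdots.$$
So the orbits are critical points, with critical value $0$, of
$$\mathcal F=\mathcal E-\Psi(\mathcal A),\qquad \Psi(\mathcal A)=\mathcal A-\tfrac\kappa2\mathcal A^2-c\mathcal A^3+\cdots.$$

**Step 2: a comparison loop.** Fix $v\in S_q$. There are $J$-holomorphic discs with any prescribed holomorphic jet [IR, Proposition 1.1]. Choose such a disc $C$ tangent to $v$, with unit $(1,0)$ tangent field $e$, such that $\mathrm{II}=(\nabla_ee)^\perp$ and $\nabla_e\mathrm{II}$ vanish at $q$.

Since $\Theta(e,\bar e)=0$, we have $(\nabla_{\bar e}e)^\perp=0$, and $\nabla$ induces the Levi-Civita connection of $C$. The Gauss and Codazzi equations read
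$$K_C=K(e)-|\mathrm{II}|^2,\qquad \nabla_{\bar v}\mathrm{II}=-r,\qquad r:=(R(v,\bar v)v)^\perp .$$

Let $\gamma_0\subset C$ be the geodesic circle of radius $\sqrt2\,\varepsilon$ about $q$, parametrized by polar angle. Its speed is constant up to $O(\varepsilon^4)$. A function $w$ on $C$ has mean $w(q)+\varepsilon^2\square w+O(\varepsilon^3)$ over $\gamma_0$, where $\square w=\nabla_v\nabla_{\bar v}w$.

For geodesic discs, $d(\text{length}^2)/d(\text{area})=4\pi-2\int K_C$. Hence $\mathcal A_0=\varepsilon^2+O(\varepsilon^4)$ and
$$\mathcal E_0=\mathcal A_0-\tfrac12K\mathcal A_0^2-\tfrac16(\square K_C)\mathcal A_0^3+O(\varepsilon^7).\tag{3.5}$$

**Step 3: the critical value.** Trivialize $TC$ and its normal bundle by radial parallel transport, so that $\dot\gamma_0=\varepsilon e^{it}v+O(\varepsilon^3)$. Write nearby loops as $\exp^\nabla_{\gamma_0}y$, with $y=\sum y_ke^{ikt}$.

The loop $\gamma_0$ solves the equation of motion up to $O(\varepsilon^2)$. To leading order, $y_0$ and $y_1$ measure the change of centre and radius vector of an orbit. The inverse function theorem therefore gives an orbit with $y_0=y_1=0$ and $y=O(\varepsilon^2)$.

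We expand $\mathcal F$ on this slice. There $\mathcal A-\mathcal A_0=O(\varepsilon^4)$, so $\Psi$ can be replaced by its tangent line, of slope $\lambda=\Psi'(\mathcal A_0)=1-\kappa\varepsilon^2+\cdots$.

The linear term is the mean of
$$-2\operatorname{Re}\langle y,\ \nabla_t\dot\gamma_0-i\lambda\dot\gamma_0+U\rangle,\qquad U=\nu(\dot\gamma_0)^\sharp .$$
The vector $\nabla_t\dot\gamma_0-i\lambda\dot\gamma_0$ is $O(\varepsilon^4)$ outside mode $1$. Its normal part $\mathrm{II}(\dot\gamma_0,\dot\gamma_0)$ is $O(\varepsilon^5)$ in mode $-2$. The vector $U$ is normal, and up to $O(\varepsilon^4)$ its only modes are
$$U_{-2}=\varepsilon^2u,\qquad |U_{-3}|=\varepsilon^3|D\nu|,\qquad |U_{-1}|=\varepsilon^3|\bar D\nu|.$$

Put $Y=y+\bar y$ and $Y'=\nabla_tY+\Theta(Y,\dot\gamma_0)$. The quadratic term is half the mean of
$$g(Y',Y')+g\big(R(Y,\dot\gamma_0)Y+(\nabla_Y\Theta)(Y,\dot\gamma_0)+\Theta(Y,Y'),\dot\gamma_0\big)-\lambda\beta(Y,Y').$$
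We expand its coefficients in $\varepsilon$.

- At order $0$ it is $\sum k(k-1)|y_k|^2$.
- At order $1$ it involves $N$ evaluated on $e^{it}v$ and two of $y,\dot y$. It couples only modes $k$ and $-1-k$, so on the slice it does not involve $y_{-2}$.
- At order $2$, its value on $ue^{-2it}$ is
$$h=5F-2\kappa\phi+|a|^2+\operatorname{Re}\langle a,a-b\rangle-\mathcal R(u).$$

Here $F=R(v,\bar v,u,\bar u)$, and $a,b$ are formed with $y=u$. The first two terms of $h$ come from $\lambda$ and from the normal connection $\partial_t-i\varepsilon^2R(v,\bar v)+O(\varepsilon^3)$. The other three come from $|\Theta(Y,\dot\gamma_0)|^2$, from $\Theta(Y,\Theta(Y,\dot\gamma_0))$, and from the curvature. All remaining terms have nonzero frequency.

It follows that $y_k=U_k/(k(k-1))+O(\varepsilon^4)$ at the critical point. The leading cubic term has mean zero, because $\pm2\pm2\pm2\ne0$. Therefore
$$0=\mathcal E_0-\Psi(\mathcal A_0)-\sum_{k\ne0,1}\frac{|U_k|^2}{k(k-1)}+\frac{\varepsilon^6}{36}h+O(\varepsilon^7).\tag{3.6}$$
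By Parseval's identity, the sum equals
$$\tfrac16\mathcal E_0^2(\phi+\varepsilon^2\square\phi)-\tfrac1{12}\varepsilon^6|D\nu|^2+\tfrac13\varepsilon^6|\bar D\nu|^2+O(\varepsilon^7),$$
where $\phi=|\nu(e)|^2$ on $C$.

**Step 4: comparing coefficients.** Insert (3.5) in (3.6). The coefficient of $\mathcal A_0^2$ gives (3.1). Hence $\square K_C=-\frac13\square\phi-|r|^2$, and the coefficient of $\mathcal A_0^3$ gives
$$36c=4\square\phi-6|r|^2-6K\phi-3|D\nu|^2+12|\bar D\nu|^2-h.$$
Commuting derivatives on $V^*\otimes(T^{1,0}C)^{-2}$ gives
$$\square\phi=2\operatorname{Re}\langle D\bar D\nu,\nu\rangle+|D\nu|^2+|\bar D\nu|^2+2K\phi+F.$$
By (3.3), $R(v,\bar v,\cdot,\bar v)=\frac13(2b-a)$ on $v^\perp$. Also $(2b-a)(v)=-\phi$, so $9|r|^2=|2b-a|^2-\phi^2$. Substituting (3.1) and (3.4) now yields
$$2K\phi+4F-6|r|^2-h=8\mathcal R(u).$$
This proves (3.2). ∎

## 4. Analyticity and the volume polynomial

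By (2.1) and (3.3), the curvature is polynomial in $\Theta$ and $\nabla\Theta$. By (2.2), so is $\nabla_{\bar i}\nabla_{\bar j}N$. Apply $\nabla_i\nabla_j$ to the latter, commute derivatives, and pass to Levi-Civita derivatives. We obtain a system
$$\operatorname{Ric}(g)=F_1(g,J,\Theta,\nabla\Theta),\qquad \Delta J=F_2(g,J,\Theta,\nabla\Theta),$$
$$\Delta^2\Theta=F_3(g,J,\Theta,\dots,\nabla^3\Theta),$$
with analytic $F_i$.

Regard $g,J,\Theta$ as independent unknowns in harmonic coordinates. Give them Douglis–Nirenberg weights $5,5,4$, and give the equations weights $-3,-3,0$. The principal symbol is block triangular, and its diagonal blocks are nonzero multiples of $|\xi|^2,|\xi|^2,|\xi|^4$. Smooth solutions of analytic elliptic systems are analytic [M]. So $g$ and $J$ are real analytic.

The return map of §2 is therefore exactly the identity, and $f$ is analytic. Near the zero section, $I$ generates a Hamiltonian circle action which rotates the normal bundle $V$ with weight one.

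The Liouville volume of $\{E\le E_0\}$ is proportional to $E_0^m$. By the Duistermaat–Heckman formula [DH], it is also a polynomial in $I$:
$$\frac{(2\pi f(I))^m}{m!}\int_Q\frac{\beta^m}{m!}=\sum_{j=0}^m\frac{(2\pi I)^{m+j}}{(m+j)!}\int_Qs_j\frac{\beta^{m-j}}{(m-j)!}.\tag{4.1}$$
Here $s_0=1,\ s_1=c_1,\ s_2=c_1^2-c_2,\dots$ are the Segre classes. Thus
$$f=I\,P(I)^{1/m},\qquad P\in\mathbb R[I],\quad P(0)=1,\quad \deg P\le m.$$
Write $T=\sum t_nE^n$. By Lagrange inversion, $t_{n-1}$ is the coefficient of $I^{n-1}$ in $P^{-n/m}$.

## 5. Reduction modulo $p$

The next lemma uses the standard ranking argument of Ritt–Kolchin differential algebra.

**Lemma 3.** *Let $\mathcal O$ be the ring generated by all partial derivatives of finitely many analytic functions $h_i$ on a ball. Only finitely many primes are invertible in $\mathcal O$.*

*Proof.* The ring is a domain. Order the symbols $\partial^\alpha h_i$ by $|\alpha|$ and then lexicographically. Call a symbol *dependent* if its function is algebraic over the field generated by the preceding ones, and *free* otherwise.

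Differentiate a minimal relation for a dependent symbol $w$. This expresses each proper derivative of $w$ as an integer polynomial in earlier symbols and $1/s_w$, where $s_w\ne0$ is the derivative of the relation with respect to $w$.

By Dickson's lemma, all dependent symbols are derivatives of finitely many of them. Let $s$ be the product of the corresponding $s_w$. Then $\mathcal O[1/s]$ is generated by $1/s$, these finitely many symbols, and the free symbols. It is therefore a polynomial ring over a finitely generated domain of characteristic zero. In such a ring only finitely many primes are invertible. ∎

**Lemma 4.** *Let $\mathcal O_0\subset\mathbb C$ be a finitely generated ring containing $1/m$ and the coefficients of $P$. For every sufficiently large prime $p$, there is a homomorphism from $\mathcal O_0$ to a field of characteristic $p$ that kills $t_n$ for all $p/2<n<2p/3-1$.*

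*Proof.* Choose an analytic chart and an analytic unitary frame. Put $L=Z-iX$ and $M=T(E)L$. Let $\mathcal O$ be generated by $\mathcal O_0$ and all derivatives of the coefficients of $L$, viewed as a polynomial in $v,\bar v$. Let $p$ be a large prime, so that it is not invertible in $\mathcal O$.

Grade $\mathcal O[[v,\bar v]]$ by degree and by $Z$-weight. A derivation has *type* $(k,w)$ if it raises these by $k$ and $w$. A derivation is determined by its values on $\mathcal O$, $v_j$ and $\bar v_j$. So a nonzero one has $|w|\le k+2$ and $w\equiv k \pmod 2$. The same holds over $\mathcal O\otimes\mathbb Q$ and over $\mathcal O/p$.

We use only the type $(0,0)$ and types with $k\ge1$, for which $|w|\le3k$. Call a type *negligible* if $|w|+3k\ge4p-6$. The negligible types span a Lie ideal, and they include all types with $|w|\ge p$.

Average the fibrewise Euler field $H$ over the circle action generated by $iM$. Then subtract, successively, the averages of the terms of type $(k,0)$ with $k\geq1$. This produces a formal vector field
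$$\tilde H=H+\sum_{k\ge1,\ w\ne0}H_{k,w},\qquad [M,\tilde H]=0.$$
The commutation relation expresses $wH_{k,w}$ through brackets of components of $M$ with lower-order components of $\tilde H$. By induction, all non-negligible components of $\tilde H$ have coefficients in $\mathcal O\otimes\mathbb Z_{(p)}$. Moreover, $[L,\tilde H]$ is $L$ times a first integral, so $\operatorname{ad}_L^2\tilde H=0$.

Now work modulo $p$ and modulo negligible types. The operator $L^p$ is a derivation, and $\operatorname{ad}(L^p)=(\operatorname{ad}L)^p$. Hence $Y=L^p-M$ commutes with $L$ and with $\tilde H$.

If $Y\neq0$, a nonzero component of lowest order commutes with $Z$ and $H$. Its type then satisfies $k\equiv w\equiv0\pmod p$. Being non-negligible, it has $w=0$, so $k$ is even, and $3k<4p$ forces $k=0$. But the component of order zero is $Z^p-Z=0$. Thus $Y=0$.

Finally, $L^p$ has no component of order greater than $p$. In the stated range of $n$, the component $t_nE^nZ$ of $M$ has order $2n>p$ and is not negligible. So $t_n\in p\mathcal O$. Take the quotient by a maximal ideal containing $p$. ∎

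**Proposition 5.** *Either $f=I+\frac\kappa2I^2$, or $f=I\sqrt{1+2cI^2}$ with $c>0$.*

*Proof.* Write
$$f=I\prod_{j=1}^k(1-I/x_j)^{\mu_j/\ell},\qquad \gcd(\ell,\mu_1,\dots,\mu_k)=1,\qquad d=\sum\mu_j\le\ell,$$
with distinct $x_j$. If $\ell=1$ we are done. Otherwise every $\mu_j<\ell$, and
$$2c=\Big(\sum\frac{\mu_j}{\ell x_j}\Big)^2-\sum\frac{\mu_j}{\ell x_j^2}.$$
If all $x_j$ were real, Cauchy–Schwarz would give $c<0$. So there is a pair of conjugate roots, with equal multiplicities. It remains to exclude two cases:

- (a) $k\ge3$, or $k=2$ and $d<\ell$. Put $n_0=1$.
- (b) $k=\ell=2$ and $\kappa\ne0$. Put $n_0=0$.

Let $F=f^\ell\in\mathbb R[I]$ and $z=E^\ell$. For a polynomial $h$, let $[h]_n$ be the coefficient of $I^{n-1}$ in $hP^{-n/m}$. By Lagrange inversion,
$$\ell hF/F'=h(I)\,E\,T=\sum_n[h]_nE^n .$$
Let $\Upsilon_h$ be the part of this series with $n\equiv n_0\pmod\ell$. We have $\Upsilon_1\ne0$, since $[1]_1=1$ and $[1]_2=-\kappa$.

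*Claim.* There is $q\in\mathbb C[z]$ with $q(0)=1$ such that, for every $h$,
$$q(z)\Upsilon_h=\mathcal D_h\Upsilon_1+\text{a polynomial},\qquad \mathcal D_h\in\mathbb C[z^{\pm1}][E\partial_E].\tag{5.1}$$

To prove this, consider the permutation representation of the Galois group of $F(I)-z$ over $\mathbb C(z)$. Evaluating $\ell hF/F'$ on the roots defines an equivariant linear map $\iota_h$ from this representation to the splitting field. We have $\Upsilon_h=\iota_h\xi$, where $\xi$ is the combination of the roots $I(\zeta E)$, $\zeta^\ell=1$, with coefficients $\zeta^{-n_0}/\ell$.

In case (a), $\xi$ is an eigenvector of the monodromy at $z=0$, and its eigenvalue is a primitive $\ell$-th root of unity. This eigenvalue is simple, because the other cycles have lengths $\mu_j<\ell$. So $\xi$ lies in an irreducible subrepresentation $U$.

In case (b), the quartic $F$ is indecomposable. Otherwise it would be symmetric about its unique double root $0$, which would give $\kappa=0$. Its Galois group is thus primitive and contains a transposition, so it is $S_4$. Hence $\xi$ lies in an irreducible $U$ up to an invariant vector. The map $\iota_h$ sends that invariant vector to a polynomial in $z$, which is zero for $h=1$.

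In both cases $\iota_1|_U$ is injective. Since the corresponding Wronskian is nonzero, there is a unique differential operator of order less than $\dim U$ taking $\iota_1\xi'$ to $\iota_h\xi'$ for all $\xi'\in U$. By uniqueness, its coefficients lie in $\mathbb C(z)$. As $\Upsilon_{Fh}=z\Upsilon_h$, one denominator serves for all $h$. This proves the claim.

Put $h_0=q(F)$ and $b=\deg h_0+k$. Choose $\mathcal O_0$ containing the $x_j^{\pm1}$, the $(x_i-x_j)^{-1}$, and all coefficients in (5.1) for $h=h_0I^i$, $0\le i<b$. Fix a small $\delta>0$. Take a large prime $p\equiv-1\pmod\ell$, and take
$$n\equiv n_0\pmod\ell,\qquad n=(\tfrac12+\delta)p+O(1).$$

Reduce by the homomorphism of Lemma 4. By (5.1), the coefficients of $I^{n-b},\dots,I^{n-1}$ in $y=h_0P^{-n/m}$ vanish. The series $y$ solves
$$\frac{y'}{y}=\frac{h_0'}{h_0}-\sum_j\frac{n\mu_j/\ell}{I-x_j}.$$
Clear denominators and substitute the truncation $y_0$ of $y$ below degree $n-b$. The error is $O(I^{n-1})$ and has degree at most $n-2$, so it vanishes. Thus $y_0$ is a nonzero polynomial solution.

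Since $h_0(x_j)=1$, the order of $y_0$ at $x_j$ is congruent to $-n\mu_j/\ell$ modulo $p$. Let $e_j\in[0,p)$ represent this residue. Then $\sum e_j\le\deg y_0<n$.

In case (a), $(p+n)/\ell$ is an integer, and $e_j+\mu_j(p+n)/\ell$ is a positive multiple of $p$. For small $\delta$ this gives
$$\sum e_j\ge kp-\tfrac d\ell(p+n)\ge n.$$
In case (b), $\sum e_j=2p-n\ge n$. Both are contradictions. ∎

## 6. The exceptional case and positive curvature

In this section suppose that $f=I\sqrt{1+2cI^2}$ with $c>0$, or that $f=I+\frac\kappa2I^2$ with $\kappa>0$.

Then $f'>0$ on $[0,\infty)$. By analyticity the flow has period $2\pi T(E)$ at every energy. Also $T\sqrt E$ has a positive limit as $E\to\infty$. Hence the fields $T(E)(iZ+\sqrt E\,X)$ generate a continuous family of smooth circle actions $\rho_E$ on $S$, for $E\in[0,\infty]$. This family joins the fibre rotation to the geodesic flow. Nearby actions of a compact group on a closed manifold are conjugate [P], so every $\rho_E$ is free.

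In particular all geodesics are closed. By the Bott–Samelson–McCleary theorem [ALR, Theorem 1.1], the universal cover of $Q$ has the integral cohomology ring of a compact rank one symmetric space. Replace $Q$ by this cover, which is compact and has the same function $f$. Since $Q$ is symplectic, its cohomology ring is that of $\mathbb{CP}^m$.

**The case $f=I\sqrt{1+2cI^2}$ does not occur.** Let $\mathcal L$ be a Hermitian line bundle whose Chern class generates $H^2(Q;\mathbb Z)$, with curvature a constant multiple of $\beta$. By analytic continuation, its holonomy along the orbits of $\rho_E$ is $e^{2\pi i\vartheta(E)}$, where $\vartheta$ is a constant multiple of
$$\mathcal A=2f/f'-I=I/(1+4cI^2).$$
Thus $\vartheta(0)=\vartheta(\infty)=0$. Parallel transport multiplied by $e^{-i\vartheta(E)t}$ lifts $\rho_E$ to the pull-back of $\mathcal L$, continuously in $E$.

On $S/\rho_E$, let $x$ be the Chern class of the descended line bundle and $e$ the Euler class of $S\to S/\rho_E$. The integer $\int x^me^{m-1}$ is independent of $E$. At $E=0$ it equals $\pm1$.

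At $E=\infty$, the geodesic flow and $v\mapsto-v$ generate a free $O(2)$-action. This action lifts to the pull-back of $\mathcal L$, since $\vartheta(\infty)=0$. Modulo $2$, both $x$ and $e$ are therefore pulled back by the double cover $S/\rho_\infty\to S/O(2)$. So the integer is even, a contradiction.

We have now proved, for every sign of $\kappa$, that
$$f=I+\tfrac\kappa2I^2,\qquad c=0.\tag{6.1}$$

**If $\kappa>0$, then $N=0$.** We may assume $m\ge2$. Split $N_{isk}=(n_s)_{ik}+(\alpha_s)_{ik}$ into its symmetric and skew parts in $i,k$. Then $(\alpha_s)_{ik}=\frac12N_{iks}$, and
$$\Phi=\sum_s\big(-\tfrac13n_s\otimes\bar n_s+n_s\otimes\bar\alpha_s+\alpha_s\otimes\bar n_s+\alpha_s\otimes\bar\alpha_s\big).$$
Define positive semidefinite matrices $\mathsf p_{st}=\frac13\langle n_s,n_t\rangle$ and $\mathsf q_{st}=\langle\alpha_s,\alpha_t\rangle$. Both have trace $\frac14|N|^2$. As matrices in $k,l$, the cyclic identity gives
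$$N_{kab}\bar N_{lab}=3\mathsf p+\mathsf q,\qquad N_{abk}\bar N_{abl}=4\mathsf q,\qquad N_{kab}\bar N_{bal}=2\mathsf q.$$
Consequently
$$\Phi_{i\bar ik\bar l}=\mathsf q-\mathsf p,\qquad \Phi_{k\bar ii\bar l}=-\mathsf p-\mathsf q,\qquad |\Phi|^2=|\mathsf p|^2+6\langle\mathsf p,\mathsf q\rangle+|\mathsf q|^2.$$

The class $c_1$ is proportional to $[\beta]$. So (4.1) and (6.1) show that $(c_1^2-2c_2)[\beta]^{m-2}/[\beta]^m$ has the same value as on $\mathbb{CP}^m$ with curvature $\kappa$. By Chern–Weil theory, this number is a fixed nonzero multiple of the mean of $|R_{i\bar ik\bar l}|^2-|R_{i\bar jk\bar l}|^2+|R_{ijk\bar l}|^2$. Subtracting the model value gives
$$\int|\nabla^{0,1}N|^2=\int\Big(8\langle\mathsf p,\mathsf q\rangle-\tfrac\kappa2|N|^2\Big).\tag{6.2}$$

The torsion is trace-free, so we may integrate by parts as usual. Following Sekigawa's method, commute $\nabla_p$ past $\nabla_{\bar p}$, and then past $\nabla_{\bar k}$. This gives
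$$\int|\nabla^{1,0}N|^2=\int\Big(|\nabla^{0,1}N|^2-\tfrac{3(m+1)}2\kappa|N|^2+6|\mathsf p|^2-6|\mathsf q|^2\Big),$$
$$\begin{aligned}\int\nabla_pN_{ijk}\overline{\nabla_kN_{ijp}}&=\int\Big(|\nabla_{\bar k}N_{ijk}|^2-\big(2R_{p\bar ki\bar s}N_{sjk}+R_{p\bar kk\bar s}N_{ijs}\big)\bar N_{ijp}\Big)\\&\ge\int\Big(-\tfrac{m+4}2\kappa|N|^2+6|\mathsf p|^2+16\langle\mathsf p,\mathsf q\rangle+2|\mathsf q|^2\Big).\end{aligned}$$
Here we used $\Phi_{p\bar ki\bar s}N_{sjk}\bar N_{ijp}=-3|\mathsf p|^2-6\langle\mathsf p,\mathsf q\rangle+|\mathsf q|^2$.

By Cauchy–Schwarz, the first left-hand side is at least the second. With (6.2) we get
$$\int\big(m\kappa|N|^2+8\langle\mathsf p,\mathsf q\rangle+8|\mathsf q|^2\big)\le0 .$$
Hence $N=0$.

## 7. Nonpositive curvature

Now let $\kappa\le0$, and recall that $c=0$. Let $\Sigma=\{\nu=0\}\subset S$. For a real tangent vector $\xi$ to $TQ$ at a point of $\Sigma$, with horizontal part $y$ and vertical part $\eta$, put
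$$\psi(\xi)=\nabla_\xi\nu=G\eta+\Gamma y+\Lambda y .$$
Here $\Gamma y=(\nabla_yN)(v,\cdot,v)$ is linear in $y$, and $\Lambda y=(\nabla_{\bar y}N)(v,\cdot,v)$ is antilinear.

**Lemma 6.** *Every word in $D,\bar D$ applied to $\nu$ vanishes on $\Sigma$. The flows of $\operatorname{Re}D$, $\operatorname{Im}D$ and $iZ$ preserve $\Sigma$ and $\ker\psi$.*

*Proof.* Let $\mathcal I_k$ be the ideal generated by the components of the words of length at most $k$ applied to $\nu$, and by their conjugates. By (3.3), $R(v,\bar v)v\equiv\kappa v$ modulo $\mathcal I_0$. Each word is an eigenvector of $Z$. So the letters of a word of length $k$ commute modulo $\mathcal I_{k-2}$. Applying $(D\bar D)^{k-1}$ to (3.2) gives
$$\sum_{i+j=k}\Big(\frac{(k-1)!\,(i+4j)}{i!\,j!}\Big)^2|D^i\bar D^j\nu|^2\in\mathcal I_{k-1}\mathcal I_{2k}.$$
By induction all words vanish on $\Sigma$.

Next take a curve, with parameter $\tau$, tangent to a vector in $\ker\psi$. If the words of length less than $k$ are $O(\tau^2)$ along it, the same relation shows that those of length $k$ are $O(|\tau|^{3/2})$. By smoothness they are $O(\tau^2)$. Both invariance statements now follow from analyticity. ∎

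On $\Sigma$ we have $[D,\bar D]=-\kappa Z$. So the three flows generate an action of a unimodular Lie group $\mathsf G$, locally isomorphic to $SL_2(\mathbb R)$ or to the Euclidean group of the plane.

We use standard facts about subanalytic sets (see [BM]). Successively removing the regular points of top dimension partitions $\Sigma$ into finitely many subanalytic manifolds. These strata are $\mathsf G$-invariant. A relatively compact subanalytic manifold has finite volume. Applying this to graphs, a bounded smooth subanalytic section over such a manifold has integrable derivative.

**An invariant measure.** Define one-forms on $S$ by $\theta(\xi)=\langle y,v\rangle$ and $\varphi(\xi)=\langle\eta,v\rangle$. On a stratum of dimension $2m+2d+1$, put
$$\Omega=\varphi\wedge(d\varphi)^d\wedge\beta^m .$$
On $\Sigma$ we have $\nu=\bar D\nu=0$. So (2.1), (3.3) and Cartan's formula give, on each stratum and for $X_1=D+\bar D$,
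$$\mathcal L_{X_1}\theta=\varphi=-\mathcal L_{X_1}\bar\theta,\qquad \mathcal L_{X_1}\varphi=\kappa(\bar\theta-\theta),\qquad \mathcal L_{X_1}\beta=i\,d(\bar\theta-\theta).$$

Thus $\Omega$ lies in a finite-dimensional $\mathcal L_{X_1}$-invariant space of integrable forms. The eigenvalues on this space are integer multiples of $\sqrt{-2\kappa}$, hence real. The flow preserves the norm $\int|\Omega|$, and a bounded orbit of a linear flow with real spectrum is a fixed point. So $\mathcal L_{X_1}\Omega=0$.

The form $\Omega$ is also rotation invariant. Therefore $\mu=|\Omega|$ is a finite $\mathsf G$-invariant measure.

**Lemma 7.** *We have $G=0$ wherever $\Omega\ne0$.*

*Proof.* Where $\Omega\neq0$, the stratum submerses onto $Q$, and its tangent vectors lie in $\ker\psi$. Hence the images of $\Gamma$, $\Lambda$ and $\psi$ lie in $W=\operatorname{im}G$. By Lemma 6, the rank of $G$ is constant on $\mathsf G$-orbits there.

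Restrict to the invariant open subset where this rank takes its maximum $k$, and suppose $k\ge1$. Put $W'=(\ker G)^\perp$, and let $G^+$ be the Moore–Penrose inverse of $G$. Then $\Pi=GG^+$ and $\Pi'=G^+G$ are the orthogonal projections onto $W$ and $W'$.

**Step 1: the Hessian of (3.2).** Let $\psi_1,\psi_2,\psi_3$ be the derivatives of $D\nu$, $\bar D\nu$, $D\bar D\nu$ along $\xi$. The Hessian of (3.2) at a point of $\Sigma$ is
$$8\operatorname{Re}\langle\psi_3,\psi\rangle+8\mathcal R(\psi^\sharp)+|\psi_1|^2+16|\psi_2|^2=0.\tag{7.1}$$
So $\psi_1$ and $\psi_2$ factor through $\psi$. On vertical vectors, $\psi_1=DG+\Gamma$ and $\psi_2=\bar DG+\Lambda$. We can therefore write $\psi_1=A\psi$ and $\psi_2=(C+B)\psi$, with $A,C$ linear and $B$ antilinear, all zero on $W^\perp$. They satisfy
$$DG+\Gamma=AG,\qquad \bar DG=CG,\qquad \Lambda=BG.$$
In particular $BW\subset W$.

Put $\Xi y=(\nabla_y\nabla_{\bar v}N)(v,\cdot,v)$. This is the linear part of $\psi_2$ on horizontal vectors, so
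$$\Xi=C\Gamma+B^2G.$$
The linear part of $\psi_3$ on vertical vectors is therefore
$$D\bar DG+\Xi=(DC+CA+B^2)G.$$

Write $A=A_0+A_1$ and $C=C_0+C_1$, where $A_0=\Pi A$ and $C_0=\Pi C$. Differentiating $\Pi G=G$ gives $D\Pi=A_1+C_1^*$. Hence $\operatorname{tr}(\Pi\,DC)=D\operatorname{tr}C-|C_1|^2$. Average (7.1) over vertical vectors $\xi$ with $\psi$ in the unit sphere of $W$:
$$\begin{aligned}0={}&8\operatorname{Re}D\operatorname{tr}C+|A_0+4C_0^*|^2+|A_1|^2+8|C_1|^2\\&+8\operatorname{tr}B^2+16|B|^2+8\operatorname{tr}_{W^\sharp}\mathcal R.\end{aligned}\tag{7.2}$$
Here $\operatorname{tr}B^2$ is real and at most $|B|^2$.

**Step 2: a Riccati equation.** Put $\sigma=G^+\Gamma$. The Ricci identity gives $\bar D\Gamma=\Xi+G\,R(\cdot,\bar v)v$. Since $\Gamma=G\sigma$, it follows that
$$G\,\bar D\sigma=B^2G+G\,R(\cdot,\bar v)v .$$
Differentiating $G\Pi'=G$ gives $\Pi'D\Pi'=-\sigma(1-\Pi')$. Hence
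$$\operatorname{tr}(\Pi'\bar D\sigma)=\bar D\operatorname{tr}\sigma+|\sigma(1-\Pi')|^2,$$
and so
$$\operatorname{tr}B^2\ge\operatorname{Re}\bar D\operatorname{tr}\sigma-\operatorname{tr}_{W'}\mathcal R.\tag{7.3}$$

**Step 3: the curvature terms.** In the notation of (3.4), $Gy=2b-a$, and the transpose satisfies $G^ty=2a-b$. Both $W'$ and $W^\sharp=(\ker G^t)^\perp$ are orthogonal to $v$. For $y\perp v$,
$$\mathcal R(y)=\tfrac\kappa2|y|^2-\tfrac19\big(|Gy|^2+|G^ty|^2+\operatorname{Re}\langle Gy,G^ty\rangle\big).$$
Put $\varrho=|G^t\Pi'|$ and $\tau=\operatorname{Re}\langle G,G^t\rangle$, so that $|\tau|\le|G|\varrho$. Then
$$9\big(\operatorname{tr}_{W^\sharp}\mathcal R-3\operatorname{tr}_{W'}\mathcal R\big)\ge-9k\kappa+|G|^2+2\tau+3\varrho^2\ge\tfrac23|G|^2.$$
Set $s=\operatorname{tr}(A_0+4C_0^*)$. Combining this estimate with (7.2) and (7.3) gives
$$\operatorname{Re}\bar D\big(8\,\overline{\operatorname{tr}C}+24\operatorname{tr}\sigma\big)+\tfrac1k|s|^2+\tfrac{16}{27}|G|^2\le0.\tag{7.4}$$

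**Step 4: integration.** Let $\hat G$ be the $k$-th exterior power of $G$ divided by its norm. Since $\operatorname{tr}A=\operatorname{tr}(DG\,G^+)+\operatorname{tr}\sigma$ and $\operatorname{tr}C=\operatorname{tr}(\bar DG\,G^+)$, we have
$$s=5\,\overline{\operatorname{tr}C}+2\langle D\hat G,\hat G\rangle+\operatorname{tr}\sigma .$$

The section $\hat G$ is bounded and subanalytic, so $D\hat G\in L^1(\mu)$. Also $\sigma\in L^1(\mu)$. Indeed, let $j$ be the operator norm of the minimal lift of $T_qQ$ to the stratum. The equation $\psi=0$ gives $|\sigma|\le\text{const}\cdot j$, while $\mu\le\text{const}\cdot\mathrm{vol}/j$.

The expression under $\bar D$ in (7.4) thus has the form $\frac85s+w$ with $w\in L^1(\mu)$.

Pull (7.4) back to $\mathsf G$ by the orbit map of a point $x$. Multiply by $\chi^2$, where $0\ne\chi\in C_c^\infty(\mathsf G)$ is real, and integrate by parts. Cauchy–Schwarz gives
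$$\int_{\mathsf G}\chi^2|s|^2\le\text{const}\Big(1+\int_{\operatorname{supp}\chi}|w|\Big),$$
with a constant independent of $x$. Integrating in $x$ and using the invariance of $\mu$ gives $s\in L^2(\mu)$.

Now repeat the two integrations. By Fubini's theorem, the derivative term contributes
$$-\operatorname{Re}\Big[\int_{\mathsf G}\bar D(\chi^2)\cdot\int\big(\tfrac85s+w\big)\,d\mu\Big]=0.$$
So $\int|G|^2d\mu=0$, contradicting $k\ge1$. ∎

**End of the proof.** By Sard's theorem, for almost every $q$ all strata are transverse to $S_q$. The set $\Sigma_q$ is a circle bundle over a complex projective variety. Near each point of a dense open subset of $\Sigma_q$, it coincides with the fibre of a single stratum, and the variety is smooth of some dimension $d$. There $\varphi\wedge(d\varphi)^d$ is a volume form on the fibre, so $\Omega\ne0$.

By Lemma 7 and continuity, $G=0$ on $\Sigma_q$. By Lemma 1, $N_q=0$. Hence $N=0$ everywhere.

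Together with §6, this shows that $J$ is integrable for every sign of $\kappa$. By (3.1), the Kähler metric $g$ has constant holomorphic sectional curvature $\kappa$. This proves the Theorem. ∎
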